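\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\aaa}{\mathbb A}
\newcommand{\bc}{\mathbb C}
\newcommand{\bq}{\mathbb Q}
\newcommand{\ff}{\mathbb F}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{Finite automorphism groups of affine spaces\\ without fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the finite groups which act algebraically on some complex
affine space without fixed points; in particular, the Fixed Point Problem
has a negative answer. We also show that, for $n=3,4$, every finite subgroup
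of $\Aut(\aaa^n_\bc)$ is isomorphic to a subgroup of $GL_n(\bc)$.
\end{abstract}

\section{Introduction}

The Fixed Point Problem asks whether every algebraic action of a reductive
group on $\aaa^n_\bc$ has a fixed point. See \cite{PR}, \cite{Kr}.
For finite groups, Petrie and Randall \cite{PR} proved that it does unless
the group acts without fixed points on a finite contractible complex.
The latter groups were determined by Oliver \cite{Ol}.

We show that each of Oliver's groups acts without fixed points on some affine
space, already over $\bq$. Examples are $\mathfrak A_5$ and
$C_{30}\times C_{30}$. See Theorem \ref{th:main} in Section \ref{sec:main}.

The closest earlier examples known to us are of two kinds. The actions without
fixed points in \cite{DMP} are on real algebraic varieties which are
diffeomorphic to $\mathbb R^n$. The non-linearizable actions on $\aaa^n_\bc$
in \cite{Sch}, \cite{MMP} come from equivariant vector bundles over
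representations, and they have fixed points.

Section \ref{sec:top} contains the topological results which we use.
In Sections \ref{sec:gen} and \ref{sec:SR}, we convert elementary collapses
of simplicial complexes into changes of coordinates. This allows us to
recognize certain hypersurfaces as affine spaces, after multiplication by an
affine space. The collapses need not respect the group action.

In Section \ref{sec:low}, we prove that a finite group acting faithfully on
$\aaa^3_\bc$ or $\aaa^4_\bc$ has a fixed point unless it is
$\mathfrak A_5\times C_m$. This determines the finite subgroups of
$\Aut(\aaa^3_\bc)$ and $\Aut(\aaa^4_\bc)$ up to isomorphism, and their
Jordan constants. The question of fixed points for the remaining groups in
these two dimensions is left as a conjecture in Section \ref{sec:conj}.

\section{Actions on contractible complexes, according to
\cite{Ol}, \cite{Wh} and \cite{PR}}
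\label{sec:top}

A finite group $G$ is an {\it Oliver group} if it has no normal subgroups
$P\subset H$ such that $H/P$ is cyclic and both $P$ and $G/H$ have prime
power order (possibly $1$).

\begin{theorem}[Oliver \cite{Ol}; for $\mathfrak A_5$, Floyd and Richardson \cite{FR}]
Every Oliver group acts simplicially on a finite contractible simplicial
complex $K$ without fixed points in $|K|$.
\label{th:oliver}
\end{theorem}

Let $\sigma\ne\emptyset$ be a face of a simplicial complex $M$, and suppose that
$\tau=\sigma\cup\{j\}$ is the only face properly containing $\sigma$.
The removal of $\sigma$ and $\tau$ is an {\it elementary collapse}.

\begin{theorem}[Whitehead \cite{Wh}]
Every finite contractible simplicial complex $K$ is contained in a finite
simplicial complex $L$ which collapses both to $K$ and to a vertex.
\label{th:wh}
\end{theorem}

Coning the collapse of $L$ to a vertex shows that the cone over $L$ collapses
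to $L$. Thus {\it the cone over $L$ collapses to $K$}.

A complex variety is {\it $F$-acyclic} if it has the homology of a point with
coefficients in $F$. An $\ff_p$-acyclic variety is $\bq$-acyclic.
We denote by $\chi$ the Euler characteristic.

\begin{theorem}[Smith theory and the Lefschetz formula; see \cite{PR}]
Let a finite group $H$ act algebraically on a complex affine variety $Y$.

(1) If $H$ is a $p$-group, then $\chi(Y^H)\equiv\chi(Y)\pmod p$.
If, moreover, $Y$ is $\ff_p$-acyclic, then so is $Y^H$.

(2) If $H$ is cyclic and $Y$ is $\bq$-acyclic, then $\chi(Y^H)=1$.

(3) Consequently, if $Y$ is $\bq$-acyclic and $H$ has a cyclic normal subgroup
of prime power index, then $Y^H\ne\emptyset$.
\label{th:smith}
\end{theorem}

\section{An example related to a path with three vertices, and the general theory}
\label{sec:gen}

Consider the path with edges $\{1,2\}$ and $\{2,3\}$. Its only minimal
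non-face is $\{1,3\}$, and we attach to it the polynomial
$$
\Phi=x_1+x_2+x_3+ux_1x_3 .
$$
Collapsing the edge $\{1,2\}$ creates the non-face $\{1\}$, and the polynomial
becomes $\Phi+wx_1$. This is obtained from $\Phi$ by the change of
coordinates $x_2\mapsto x_2+wx_1$. We put this observation in a form which
does not depend on the ambient space.

Until the end of Section \ref{sec:main}, $k$ is a field of characteristic zero.
Algebras are commutative and finitely generated over $k$; the zero algebra is
allowed. An algebra $A$ is {\it stably polynomial} if there is an isomorphism
$A[z_1,\dots,z_e]\cong k[y_0,\dots,y_n]$. An element $\varphi\in A$ is a
{\it stable coordinate} if some such isomorphism takes $\varphi$ to $y_0$.
In this case $A/(\varphi-c)$ is stably polynomial for all $c\in k$.

A {\it presentation} of an algebra $R$ is a surjection $P\to R$ with $P$
stably polynomial. Its {\it enlargements} are the presentations
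$P[y_1,\dots,y_N]\to R$ with $y_i\mapsto0$.
Let $g\in R$. Choose a lift $\tilde g\in P$ and generators $f_1,\dots,f_r$
of the kernel. The element
$$
\Phi=\tilde g+u_1f_1+\dots+u_rf_r\in P[u_1,\dots,u_r]
$$
is called a {\it potential} of the pair $(R,g)$.

Whether $\Phi$ is a stable coordinate does not depend on the choice of
$\tilde g$ and the $f_i$. Indeed, a change of $\tilde g$ amounts to a
translation of the $u_i$ by elements of $P$. If we add a generator
$f_{r+1}=\sum a_if_i$, the substitution $u_i\mapsto u_i-a_iu_{r+1}$ removes the
new term.

An enlargement has the potential $\Phi+\sum_{i=1}^Ny_iv_i$, which is a stable
coordinate if $\Phi$ is one. We say that $(R,g)$ is {\it split} if it has a
potential which is a stable coordinate.

\begin{lemma}
If $(R,g)$ is split, then for every presentation of $R$ the potentials of all
its sufficiently large enlargements are stable coordinates. In particular, if
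two pairs have a common potential and one of them is split, then so is the other.
\label{lem:pres}
\end{lemma}

\begin{proof}
We use the well-known stable equivalence of two embeddings in affine spaces,
which was applied to group actions by Asanuma \cite{As}.
Let $P_0\to R$ give a stable coordinate, and let $P\to R$ be any presentation.
Adjoining the same variables to $P$, $P_0$ and $R$ does not change the
potentials. So we may assume that $P=k[a]$ and $P_0=k[b]$ for tuples of
variables $a,b$, with images $\bar a,\bar b$ in $R$. Write
$\bar b=\psi(\bar a)$ and $\bar a=\phi(\bar b)$ with tuples of polynomials
$\psi,\phi$.

Compose the surjection $k[a,b]\to R$, $(a,b)\mapsto(\bar a,\bar b)$, with the
automorphism $b\mapsto b-\psi(a)$, or with the automorphism
$a\mapsto a-\phi(b)$. We get an enlargement of $P\to R$ in the first case,
and an enlargement of $P_0\to R$ in the second. These two enlargements
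therefore differ by an automorphism of $k[a,b]$. The second gives a stable
coordinate, hence so does the first.

Thus a pair with a potential $\Phi$ is split if and only if
$\Phi+\sum_{i=1}^Ny_iv_i$ is a stable coordinate for some $N$.
This gives the last statement.
\end{proof}

We say that $g$ {\it absorbs} an ideal $\mathfrak a\subset R$ if there are
generators $e_1,\dots,e_s$ of $\mathfrak a$ and an automorphism $\theta$ of
$R[w]=R[w_1,\dots,w_s]$ over $k[w]$ such that
$$
\theta\equiv{\rm id}\pmod{(w_1,\dots,w_s)},\qquad
\theta(g)=g+w_1e_1+\dots+w_se_s .
$$

\begin{lemma}
If $g$ absorbs $\mathfrak a$, then $(R,g)$ is split if and only if
$(R/\mathfrak a,g)$ is split.
\label{lem:abs}
\end{lemma}

\begin{proof}
Take a presentation $P\to R$ with a potential $\Phi$, and lift $e_i$ to
$\tilde e_i\in P$. For the presentation $P[w]\to R[w]$, the element $\Phi$ is
also a potential of $(R[w],g)$. This pair is isomorphic, by $\theta$, to
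$(R[w],g+\sum w_ie_i)$. The latter has the potential
$\Phi+\sum w_i\tilde e_i$, which is also a potential of $(R/\mathfrak a,g)$.
Apply Lemma \ref{lem:pres}.
\end{proof}

Fix a polynomial algebra $P$ and a variable $t\in P$. For a quotient
$R=P/I$, put $\widehat R=P[\lambda]/(\lambda I)$.

\begin{lemma}
If the image $g\in R$ of $t$ absorbs $\mathfrak a$, then
$(\widehat R,t-\lambda)$ is split if and only if
$(\widehat{R/\mathfrak a},t-\lambda)$ is split.
\label{lem:hat}
\end{lemma}

\begin{proof}
The algebra $\widehat R=P\oplus\lambda R[\lambda]$ is the fibre product
$P\times_RR[\lambda]$, where $R[\lambda]\to R$ sends $\lambda$ to $0$.
The base change $w_i\mapsto\lambda w_i$ turns $\theta$ into an automorphism of
$R[\lambda,w]$ over $k[\lambda,w]$ which is the identity modulo $\lambda$.
Together with the identity of $P[w]$, it defines an automorphism of
$\widehat R[w]$. This automorphism is the identity modulo $(w)$ and takes
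$t-\lambda$ to $t-\lambda+\sum w_i\lambda e_i$. So $t-\lambda$ absorbs the ideal
$(\lambda e_1,\dots,\lambda e_s)=\lambda\mathfrak a[\lambda]$. The quotient by
this ideal is $\widehat{R/\mathfrak a}$. Apply Lemma \ref{lem:abs}.
\end{proof}

\section{Split pairs defined by contractible complexes}
\label{sec:SR}

For a finite simplicial complex $M$, let $k[M]$ be its Stanley--Reisner algebra.
It has a generator $x_i$ for each vertex $i$, and a relation
$x^\nu=\prod_{i\in\nu}x_i=0$ for each non-face $\nu$. We denote by $\mm$ the
ideal generated by all the $x_i$, and put $g=\sum x_i$. For a subcomplex
$M'\subset M$, the restriction $k[M]\to k[M']$ is surjective and takes $g$ to $g$.

\begin{proposition}
Let $K$ be a finite contractible simplicial complex, and let $R\subset k[K]$ be
a subalgebra containing $g$ and $\mm^2$. Take a presentation
$k[t,y_1,\dots,y_a]\to R$ with $t\mapsto g$. Let $P\to R$ be a sufficiently
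large enlargement of it, let $f_1,\dots,f_r$ generate the kernel, and put
$h=\sum u_if_i\in P[u]$. Then:

(1) $t+h$ is a stable coordinate;

(2) the pair $(P[u]/(h-1),\,t)$ is split.
\label{prop:SR}
\end{proposition}

\begin{proof}
Take $L$ from Theorem \ref{th:wh}, and let $C$ be the cone over $L$.
For $K\subset M\subset C$, let $R_M\subset k[M]$ be the preimage of $R$.
It contains $g$ and $\mm^2$; in particular, it is finitely generated.

\medskip

{\bf Step 1.} {\it Let $M'=M\setminus\{\sigma,\tau\}$, $\tau=\sigma\cup\{j\}$,
be an elementary collapse with $K\subset M'$. Then $g$ absorbs the kernel
$\mathfrak a$ of $R_M\to R_{M'}$.}

We have $\mathfrak a=x^\sigma k[M]$, and $x^\sigma x_i=0$ for $i\notin\tau$.
Hence
$$
\mathfrak a=x^\sigma k[x_i:i\in\tau]=k[g]\cdot x^\sigma k[x_i:i\in\sigma].
$$
Since $R_M$ contains $g$ and $\mm^2$, the elements $x^\sigma$ and
$x^\sigma x_i$, $i\in\sigma$, generate $\mathfrak a$ as an ideal of $R_M$.
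Call them $e_1,\dots,e_s$. Define $\theta$ on $k[M][w]$ by
$$
\theta(x_j)=x_j+\sum w_le_l,\qquad \theta(x_i)=x_i\quad(i\ne j).
$$
(For the underlying derivations $x^\sigma\partial/\partial x_j$ of
Stanley--Reisner algebras, see \cite{BS}.)

To see that $\theta$ is well defined, let $\nu\ni j$ be a non-face. Then
$x^\sigma x^{\nu\setminus j}=0$. Otherwise $\sigma\cup(\nu\setminus j)$ would be
a face containing $\sigma$, and so $\nu\subset\tau$. Since the $e_l$ do not
involve $x_j$, the map $\theta$ is invertible. It is the identity modulo
$\mathfrak a[w]\subset R_M[w]$, so it restricts to an automorphism of $R_M[w]$.
This is the required automorphism.

\medskip

{\bf Step 2.} {\it The zero algebra is obtained from $R_C$ by two quotients by
ideals which $g$ absorbs.}

Let $z$ be the variable of the apex. Then $k[C]=k[L][z]$ and
$R_C=R_L\oplus zk[L][z]$. Put $\mathfrak n=R_L\cap\mm\subset k[L]$. Since
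$\mm^2\subset\mathfrak n\subset\mm$, this is an ideal of $k[L]$, and
$$
D=k[L]/\mathfrak n=k\oplus N,\qquad N^2=0 .
$$
Let $e_1,\dots,e_s$ generate $\mathfrak n$ as an ideal of $R_L$. In $R_C$ they
generate the ideal $\mathfrak n[z]$. The automorphism
$z\mapsto z+\sum w_le_l$ of $k[C][w]$ is the identity modulo
$\mathfrak n[z,w]$, so it restricts to $R_C[w]$. Thus $g$ absorbs
$\mathfrak n[z]$.

The quotient is $k[z]\oplus zN[z]$, and the image of $g$ is $z$. This algebra
is isomorphic over $k[z]$ to $D[z]=k[z]\oplus N[z]$, where $n\in N$ corresponds
to $zn$. The translation $z\mapsto z+w$ of $D[z,w]$ shows that $z$ absorbs the
unit ideal of $D[z]$.

\medskip

{\bf Step 3.} The zero algebra is split, since its presentation $k\to0$ has the
potential $u$. The cone $C$ collapses to $K$. By Steps 1 and 2 and Lemma
\ref{lem:abs}, the pair $(R,g)$ is split. Now (1) follows from Lemma
\ref{lem:pres}.

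If the enlargement is large enough, $P\to R$ lifts to a surjection $P\to R_C$
with $t\mapsto g$. Indeed, we lift the images of the old variables, and we send
the new ones to elements of $\ker(R_C\to R)$ which complete these lifts to a
system of generators. All the algebras of Steps 1 and 2 are then quotients
of $P$. For the zero quotient, the pair in Lemma \ref{lem:hat} is $(P,t)$,
which is split. By that lemma, $(\widehat R,t-\lambda)$ is split. Its potential
$$
t-\lambda+\sum u_i\lambda f_i=t+\lambda(h-1)
$$
is also a potential of $(P[u]/(h-1),t)$. This proves (2).
\end{proof}

\section{Classification of finite groups acting on affine spaces without fixed points}
\label{sec:main}

\begin{theorem}
A finite group $G$ acts algebraically without fixed points on $\aaa^n_\bc$ for
some $n$ if and only if $G$ is an Oliver group.

For an Oliver group $G$ and any field $k$ of characteristic zero, there is an
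action of $G$ on some $\aaa^n_k$ which has no fixed point over any extension
of $k$.
\label{th:main}
\end{theorem}

Let $G$ act on an algebra $A$. Write $A=A^G\oplus A_G$, where $A_G$ is the sum of
the non-trivial simple submodules. Let $J(A)$ be the ideal generated by $A_G$.
It is the ideal of the fixed subscheme of $\Spec A$. Since $A^GA_G\subset A_G$,
we have
\begin{equation}
J(A)=A_G+A_G\cdot A_G .
\label{eq:J}
\end{equation}
So $J(A)$ lies in the {\it subalgebra} generated by $A_G$. An equivariant
surjection $A\to A'$ maps $J(A)$ onto $J(A')$.

If $G\ne1$, an equivariant presentation has arbitrarily large equivariant
enlargements whose new variables span a module without invariants.
We use only such enlargements below.

\begin{proof}[Proof of Theorem \ref{th:main}]
The necessity is the theorem of \cite{PR}. If $P\subset H\subset G$ are as in
Section \ref{sec:top}, one applies Theorem \ref{th:smith}(1) to $P$, and then
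Theorem \ref{th:smith}(3) to the action of $G/P$ on $(\aaa^n)^P$.

Let $G$ be an Oliver group. We first construct a stably polynomial $G$-algebra
with an invariant element $t$ which is invertible on the fixed subscheme.
Then we modify $t$ into a stable coordinate without changing it on the fixed
subscheme, and take its zero fibre.

\medskip

{\bf Step 1. The algebra $R$.} Take $K$ from Theorem \ref{th:oliver}, and fix a
metric on $|K|$. By compactness, all orbits have diameter at least some
$\varepsilon>0$. After barycentric subdivisions, all simplices have diameter
less than $\varepsilon/2$. Then, for any vertices $i,j$, there is
$\gamma\in G$ such that $\gamma j$ is neither equal nor adjacent to $i$. Hence
$$
x_ix_j=x_i(x_j-x_{\gamma j})\in J:=J(k[K]).
$$
Thus $\mm^2\subset J\subset\mm$. The degree one part of $J$ has no non-zero
invariants, so $g\notin J$. Put
$$
R=k\oplus kg\oplus J\subset k[K].
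$$
This is a $G$-stable subalgebra, and $R/J=k[g]/(g^2)$.

By \eqref{eq:J}, the algebra $R$ is generated by $g$ and $k[K]_G$. So there is an
equivariant presentation
$$
P=k[t]\otimes\Sym W\to R,\qquad t\mapsto g,
$$
where $W$ is a finite-dimensional module with $W^G=0$. We enlarge $W$ so that
Proposition \ref{prop:SR} applies. Let $I$ be the kernel.

The ideal $(W)=J(P)$ maps onto $J(R)$, which equals $J$ by \eqref{eq:J}.
Therefore the image of $I$ in $P/(W)=k[t]$ is $(t^2)$. By averaging, there is an
invariant $f_1\in I$ with $f_1\equiv t^2\pmod{(W)}$. Complete it to generators
$f_1,\dots,f_r$ of $I$ such that $f_2,\dots,f_c$ are invariant and
$f_{c+1},\dots,f_r$ form a basis of a submodule of $P_G\subset(W)$.
Subtracting elements of $k[t]f_1$, we may assume that $f_2,\dots,f_c\in(W)$.

Let $G$ act on $u_1,\dots,u_r$ by the dual representation. Then
$h=\sum u_if_i$ is invariant, and
$$
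P[u]/J(P[u])=k[t,u_1,\dots,u_c],\qquad h\equiv t^2u_1\pmod{J(P[u])}.
$$

\medskip

{\bf Step 2. Two hypersurfaces with the same fixed subscheme.} Put
$$
A=P[u]/(t+h-1),\qquad B=P[u]/(h-1).
$$
By Proposition \ref{prop:SR}, the algebra $A$ is stably polynomial and the pair
$(B,t)$ is split. On the fixed subschemes, the two equations become
$t+t^2u_1=1$ and $t^2u_1=1$. Each of them makes $t$ invertible and determines
$u_1$. So
\begin{equation}
A/J(A)=k[t,t^{-1},u_2,\dots,u_c]=B/J(B).
\label{eq:fix}
\end{equation}
Consider the equivariant $P$-algebra endomorphism of $P[u]$ given by
\begin{align*}
u_1&\mapsto(1-t)u_1-tu_1(u_2f_2+\dots+u_cf_c),\\
u_i&\mapsto(1-t)u_i+tu_1f_1u_i &&(2\le i\le c),\\
u_i&\mapsto(1-t)u_i &&(i>c).
\end{align*}
It takes $h$ to $(1-t)h$, and hence $t+h-1$ to $(1-t)(h-1)$. So it defines an
equivariant homomorphism $\beta:A\to B$. Since $u_1f_1\equiv1\pmod{J(B)}$, the
homomorphism $\beta$ induces the identity in \eqref{eq:fix}.

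\medskip

{\bf Step 3. Removal of the fixed points.} By Step 2, we have
$B=\beta(A)+J(B)$. By \eqref{eq:J}, the algebra $B$ is generated by $\beta(A)$
and $B_G$. Thus $\beta$ extends to an equivariant surjection
$$
P'=A\otimes\Sym W'\to B,\qquad (W')^G=0,\quad\dim W'<\infty .
$$
It is a presentation, because $A$ is stably polynomial. By Lemma
\ref{lem:pres}, we may enlarge $W'$ so that the corresponding potentials of
$(B,t)$ are stable coordinates.

The induced map $P'/J(P')=A/J(A)\to B/J(B)$ is an isomorphism. Therefore the
kernel of $P'\to B$ lies in $J(P')$. Let $F_1,\dots,F_q$ be a basis of a
$G$-submodule which generates this kernel. Let $G$ act on new variables
$v_1,\dots,v_q$ by the dual representation. Then
$$
\Psi=t+v_1F_1+\dots+v_qF_q\in P'[v]
$$
is an invariant stable coordinate. Put $X=\Spec P'[v]/(\Psi)$.

At a fixed point of $\Spec P'[v]$, over any extension of $k$, all the $F_i$
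vanish, and $t\ne0$ by \eqref{eq:fix}. So $\Psi\ne0$ at this point. Hence $X$ has
no fixed points. Since $\Psi$ is a stable coordinate,
$X\times\aaa^e_k\cong\aaa^n_k$ for some $e$ and $n$. Letting $G$ act trivially on
$\aaa^e_k$, we obtain the required action on $\aaa^n_k$.
\end{proof}

Multiplying by the regular representation, we can make the action faithful.

\section{Finite automorphism groups of $\aaa^3$ and $\aaa^4$}
\label{sec:low}

In this section the ground field is $\bc$. For the related topological question
in real dimension at most five, see \cite{BKS}.

\begin{theorem}
Let $G\subset\Aut(\aaa^n)$ be a finite group without fixed points.
If $n=3$, then $G\cong\mathfrak A_5$. If $n=4$, then
$G\cong\mathfrak A_5\times C_m$ for some $m\ge1$.
\label{th:low}
\end{theorem}

Let $G$ be any finite subgroup of $\Aut(X)$, $X=\aaa^n$. The Jacobian determinant
defines a character $j:G\to\bc^*$. For a $p$-subgroup $P$, the variety $X^P$ is
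smooth and $\ff_p$-acyclic, hence connected. So the faithful representation
$T(P)=T_xX$ of $P$ does not depend on $x\in X^P$. These representations are
compatible with restriction and conjugation, and $\det T(P)=j|_P$.

A smooth affine $\bq$-acyclic variety of dimension at most one is a point or a
line $\aaa^1$. Every finite group acting on it has a fixed point. In particular:
\begin{equation}
\text{if $\dim X^P\le1$, then the normalizer of $P$ has a fixed point in $X^P$.}
\label{eq:line}
\end{equation}

\begin{lemma}
Let a finite group $H$ act faithfully on a smooth affine $\bq$-acyclic
surface $S$.

(1) There is a central cyclic subgroup $H_0\subset H$ with
$H/H_0\subset PGL_2(\bc)$.

(2) If the canonical bundle of $S$ is trivial, then $S^H\ne\emptyset$.
\label{lem:surf}
\end{lemma}

\begin{proof}
(1) Take a smooth equivariant completion $\bar S$ whose boundary $D$ has simple
normal crossings. With rational coefficients, $H^1(\bar S)\subset H^1(S)=0$ and
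$H^i(\bar S,D)=H_{4-i}(S)=0$ for $i=1,2$. So $D$ is connected and $H^1(D)=0$;
that is, $D$ is a tree of smooth rational curves. The group $H$ preserves a
component or a node of $D$. After blowing up the node, it preserves a component.
The kernel $H_0$ of the action on this component acts on its normal bundle by a
faithful $H$-invariant character. So $H_0$ is cyclic and central.

(2) Since $H^1(S,\bq)=0$, all units on $S$ are constant. So $H$ multiplies a
volume form by a character. Let $H_1$ be its kernel. If $H_1=1$, then $H$ is
cyclic and has a fixed point. Otherwise, every non-trivial element of $H_1$ has
only isolated fixed points, and hence exactly one by Theorem \ref{th:smith}(2).
Let $m_1,m_2,\dots\ge2$ be the orders of the stabilizers of the non-free
$H_1$-orbits. Then
$$
|H_1|-1=\sum_i|H_1|(1-1/m_i).
$$
Each term is at least $|H_1|/2$. So there is one term, and $m_1=|H_1|$.
Thus $H_1$ has a unique fixed point, and $H$ fixes it.
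\end{proof}

\begin{lemma}
Let $n=4$. If $G$ has a normal $p$-subgroup $P$ with $\dim X^P\le2$, then
$X^G\ne\emptyset$.
\label{lem:normal}
\end{lemma}

\begin{proof}
By \eqref{eq:line}, we may assume that $S=X^P$ is a surface. Then $P$ acts
faithfully on the two-dimensional normal space. If $P$ is not abelian, its centre
acts there by scalars and has the same fixed surface. So we may assume that $P$ is
abelian, with non-trivial normal characters $\psi_1,\psi_2$.

Suppose that $P$ is not cyclic. Then the groups $\ker\psi_i$ are non-trivial. They
fix two smooth hypersurfaces which meet transversally along $S$. Hypersurfaces in
$X$ are principal, so the canonical bundle of $S$ is trivial, and Lemma
\ref{lem:surf}(2) applies.

Now let $P$ be cyclic. Since $G$ permutes $\psi_1,\psi_2$, the centralizer $C$ of
$P$ has index at most $2$. Let $H\subset\bar G$ be the images of $C\subset G$ in
$\Aut(S)$.

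{\it Every non-cyclic subgroup $\bar Q\subset H$ of prime power order has exactly
one fixed point on $S$.} Indeed, let $Q$ be a Sylow subgroup of its preimage in
$C$ which maps onto $\bar Q$. Then $S^{\bar Q}=(X^Q)^P$ has Euler characteristic
$1$ by Theorem \ref{th:smith}. It is finite, since the pointwise stabilizer of a
curve on $S$ is cyclic.

So we may assume that all normal subgroups of $H$ of prime power order are cyclic.
Otherwise the largest normal subgroup of order a power of some prime has a unique
fixed point, and $\bar G$ fixes this point. We apply Lemma \ref{lem:surf}(1).

\smallskip

{\bf Case 1.} {\it $H/H_0$ is cyclic or dihedral.} Then $H$ has an abelian subgroup
of index at most $2$. Its odd part is cyclic, normal in $\bar G$, and of index a
power of $2$. Theorem \ref{th:smith}(3) applies.

\smallskip

{\bf Case 2.} {\it $H/H_0$ is $\mathfrak A_4$ or $\mathfrak S_4$.} The preimage of
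the normal four-group is nilpotent. Its Sylow $2$-subgroup is non-cyclic and
normal in $H$, contrary to the assumption.

\smallskip

{\bf Case 3.} {\it $H/H_0=\mathfrak A_5$.} Then $[H,H]$ is $\mathfrak A_5$ or
$SL_2(5)$. In the first case, $\mathfrak A_4$ fixes the unique fixed point of its
four-group. This is impossible, since $\mathfrak A_4$ does not embed in
$GL_2(\bc)$.

In the second case, the involution $z\in SL_2(5)$ is central in $\bar G$.
If $p=2$, then $S^z$ is a point or a line, and $\bar G$ has a fixed point.
This finishes the proof of the lemma for $p=2$.

Let $p$ be odd, and let $x\in S$ be the fixed point of $Q_8\subset SL_2(5)$.
Then $z=-1$ on $T_xS$. Let $Q$ be a Sylow $2$-subgroup of the preimage of
$\langle z\rangle$ in $C$. It fixes $x$ and has no invariants in $T_xS$, so
$\dim X^Q\le2$. By the case $p=2$, the normalizer $N_C(Q)$ has a fixed point.
This normalizer contains $P$, and it maps onto $H$ by the Frattini argument.
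Thus $\emptyset\ne S^H\subset\{x\}$, and $\bar G$ fixes $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:low}]
Let $n=4$. By Lemma \ref{lem:normal}, every non-trivial normal $p$-subgroup of $G$
fixes a hypersurface. So $j$ is faithful on it, and it is central. Thus the Fitting
subgroup $Z$ is central and cyclic, and $j$ is faithful on $Z$.

Let $E$ be the product of the quasi-simple subnormal subgroups of $G$. Then
$j(E)=1$, and the centre of $E$ lies in $Z$, so it is trivial. Hence $E$ is a direct
product of non-abelian simple groups. The generalized Fitting subgroup $ZE$
contains its centralizer. Since $G$ is not cyclic, it follows that $E\ne1$ and
$G/Z\subset\Aut(E)$.

No involution acts as $-1$ on its tangent representation. Indeed, each such
involution has a unique fixed point. Any two of them generate a dihedral group, so
they have the same fixed point by Theorem \ref{th:smith}(3), and $G$ would fix it.
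Therefore all involutions of $E$ have trace $0$. It follows that $E$ contains no
$(C_2)^3$, and that $T(V)$ is the regular representation for every four-group
$V\subset E$. In particular, $X^V$ is a line.

Every non-abelian simple group contains a four-group, so $E$ is simple of $2$-rank
two. By \cite{ABG}, such a group is one of $L_2(q)$, $L_3(q)$, $U_3(q)$ with $q$
odd, $U_3(4)$, $\mathfrak A_7$, $M_{11}$. For a group of Lie type, let $U$ be a
Sylow subgroup in the defining characteristic.

\smallskip

{\bf Case $U_3(4)$.} The group $U$ is non-abelian, and its centre is a four-group.
So $U$ preserves the four eigenlines of its centre in $T(U)$, a contradiction.

\smallskip

{\bf Cases $L_3(q)$, $U_3(q)$, $q$ odd.} The group $U$ is non-abelian of odd order,
so $T(U)$ has constituents of degrees $3$ and $1$. Its restriction to the central
subgroup $[U,U]$ is $3\psi+1$ with $\psi\ne1$. A diagonal element inverts $[U,U]$.
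This gives $\psi=\psi^{-1}$, a contradiction.

\smallskip

{\bf Cases $L_2(9)\cong\mathfrak A_6$, $\mathfrak A_7$, $M_{11}$.} These groups
contain $\mathfrak A_6$. Every element of order $3$ in $\mathfrak A_6$ lies in a
subgroup $\mathfrak A_4$. This subgroup has a fixed point by \eqref{eq:line}.
Its tangent representation is faithful of determinant $1$, so it is the sum of the
irreducible representation of degree $3$ and the trivial one. Hence all elements
of order $3$ have trace $1$. Then the invariants of $(C_3)^2$ have dimension
$12/9$, a contradiction.

\smallskip

{\bf Case $L_2(q)$, $q\ge11$.} The normalizer of $U$ has orbits of length
$(q-1)/2>4$ on the non-trivial characters of $U$, a contradiction.

\smallskip

{\bf Case $L_2(7)$.} In $PGL_2(7)$ the corresponding orbit has length $6$, so
$G=E\times Z$. A Sylow $2$-subgroup $D\subset E$ contains two four-groups $V,V'$.
Their normalizers contain $D$ and generate $G$. If $X^D$ is a line, then $G$
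preserves the line $X^V=X^D=X^{V'}$. If $X^D$ is a point, both normalizers fix it
by \eqref{eq:line}. In either case $G$ has a fixed point, a contradiction.

\smallskip

{\bf Case $L_2(5)\cong\mathfrak A_5$.} We have to exclude $G/Z=\mathfrak S_5$.
In this case $T(C_5)$ is the sum of the four non-trivial characters. So
$X^{C_5}=\{x\}$, and the normalizer of $C_5$ acts irreducibly on $T_xX$. Then $Z$
acts there by scalars. Its subgroups of prime order fix hypersurfaces, so $Z=1$ and
$G=\mathfrak S_5$. Choose $C_5$ normalized by $c=(1324)$. Since $c$ permutes the
four eigenlines of $C_5$ cyclically, $X^c$ is a line through $x$. Let
$V\subset D=\langle c,(12)\rangle\subset\mathfrak S_4$, where $V$ is the normal
four-group.

Suppose that $X^D$ is a line. Then $X^c=X^D=X^V$. The group $\mathfrak S_4$ acts on
this line trivially, being the normal closure of $D$. So $x$ is fixed by
$\langle\mathfrak S_4,C_5\rangle=G$.

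Suppose that $X^D=\{y\}$. Then $\mathfrak S_4$ fixes $y$ by \eqref{eq:line}, and
$T_yX$ has constituents of degrees $3$ and $1$. The latter is the sign character,
because $D$ has no invariants. Since $c$ has an invariant vector, $T_yX$ is the
permutation representation twisted by the sign. So $\langle(12),(34)\rangle$ has no
invariants in $T_yX$, and $y$ is its only fixed point. The larger group
$\mathfrak S_{\{1,2\}}\times\mathfrak S_{\{3,4,5\}}$ has a fixed point by Theorem
\ref{th:smith}(3), which must be $y$. Together with $\mathfrak S_4$ it generates
$G$, so $G$ fixes $y$.

Both conclusions are impossible. Hence $G=\mathfrak A_5\times Z$.

\smallskip

Finally, let $n=3$. Applying the above to $\aaa^3\times\aaa^1$, we get
$G=\mathfrak A_5\times Z$. A four-group in $SL_3(\bc)$ has no invariant vectors.
So a four-group of $\mathfrak A_5$ has a unique fixed point $x\in\aaa^3$, which is
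fixed by $\mathfrak A_4\times Z$. The group $\mathfrak A_4$ is irreducible on
$T_x\aaa^3$, so $Z$ acts by scalars. If $Z\ne1$, then $x$ is the only fixed point
of a central subgroup of prime order, and $G$ fixes it. Hence $Z=1$.
\end{proof}

The {\it Jordan constant} of a group is the least number $d$ such that each of its
finite subgroups has a normal abelian subgroup of index at most $d$.
For $GL_3(\bc)$ it is $360$, and for $GL_4(\bc)$ it is $25920$. See \cite{Col}.

\begin{corollary}
For $n=3,4$, every finite subgroup of $\Aut(\aaa^n_\bc)$ is isomorphic to a
subgroup of $GL_n(\bc)$. The Jordan constants of $\Aut(\aaa^3_\bc)$ and
$\Aut(\aaa^4_\bc)$ are $360$ and $25920$.
\end{corollary}

\begin{proof}
A finite subgroup with a fixed point acts faithfully on the tangent space there.
The group $\mathfrak A_5\times C_m$ embeds in $GL_3(\bc)$.
\end{proof}

\section{Conjecture and some remarks}
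\label{sec:conj}

The construction in Section \ref{sec:main} uses many variables, and it does not
determine the least dimension of an action without fixed points. By Theorem
\ref{th:low}, the following statement, which we have not proved, reduces to the
groups $\mathfrak A_5\times C_m$.

\begin{conjecture}
Every finite group acting algebraically on $\aaa^n_\bc$, $n\le4$, has a fixed point.
\end{conjecture}

The group $\mathfrak A_5$ acts smoothly without fixed points on a disc of real
dimension six. See \cite{Mor}. So a proof for $n=3$ has to use more than the
underlying smooth action.

An action on $\aaa^n$ is {\it stably linearizable} if its product with some
representation is isomorphic to a representation. Such an action has a fixed point.
An abelian group is an Oliver group exactly when at least three of its Sylow
subgroups are non-cyclic. Thus Theorem \ref{th:main} gives:

\begin{corollary}
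Every Oliver group, in particular $C_{30}\times C_{30}$, has an algebraic action on
a complex affine space which is not stably linearizable.
\end{corollary}

Every Oliver group also acts on an affine space with a disconnected fixed locus.
Indeed, in the notation of Section \ref{sec:main}, the algebra $P[u]/(t+h)$ is
stably polynomial. Its fixed subscheme is given by $t(1+tu_1)=0$, and this has two
connected components.

\end{document}
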